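\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[On dispersive decay for wave maps]{On dispersive decay for energy-critical wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that wave maps on $\R^{1+2}$ with smooth localized data and energy below the threshold converge to a constant in $L^\infty$ at exactly the linear rate $|t|^{-\frac12}$. No symmetry or smallness is assumed, and for hyperbolic targets every energy is allowed. The proof bounds the conformal energy by a bootstrap, which closes because regularity below the scaling persists and yields a Lorentz spacetime bound.
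\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper concerns the pointwise decay of solutions to the {\em wave maps equation}:
\begin{equation}\label{WM}\tag{WM}
\begin{cases}
\Box\phi=\II(\phi)(\partial^\alpha\phi,\partial_\alpha\phi),\\
(\phi,\partial_t\phi)(0,x)=(\phi_0(x),\phi_1(x)).
\end{cases}
\end{equation}
Here $\Box=\partial^\alpha\partial_\alpha=-\partial_t^2+\Delta$, and $\phi:\R_t\times\R^2_x\to M$ takes values in a closed connected Riemannian manifold $(M,g)$, isometrically embedded in Euclidean space with second fundamental form $\II$.

The rescaling $\phi(t,x)\mapsto\phi(\lambda t,\lambda x)$ maps solutions to solutions and does not change the conserved energy
\begin{equation*}
E(\phi)=\tfrac12\int_{\R^2}|\nabla_{t,x}\phi(t,x)|^2\,dx,
\end{equation*}
so \eqref{WM} is {\em energy-critical}. Fix a point $Q\in M$. We call the data {\em localized} if they are smooth, $\phi_1(x)\in T_{\phi_0(x)}M$, and $(\phi_0,\phi_1)=(Q,0)$ for $|x|\geq1$. By scaling, the choice of radius is no restriction.

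Harmonic maps are static solutions and do not disperse. Let $E(M)$ be the least energy of a nonconstant finite-energy harmonic map $\R^2\to M$, with $E(M)=\infty$ if there is none. Building on the small-energy theory of Tao and Tataru \cite{Tao01,Tat01,Tat05}, Sterbenz and Tataru \cite{ST1,ST2} proved that all solutions below this threshold are global and scatter, in the sense that a scaling-critical spacetime norm $\|\phi\|_S$ is finite. For hyperbolic targets, see also \cite{KS12,Tao09}. We do not need the definition of $S$, only the following consequences of their work.

\begin{theorem}[Threshold theorem and frequency envelopes, \cite{ST1,ST2}]\label{T:ST}
Localized data with energy less than $E(M)$ give rise to a unique global smooth solution $\phi$ of \eqref{WM}, and $\|\phi\|_S<\infty$.

Moreover, there is $\delta_0>0$ with the following property. Let $\phi$ be a global smooth solution with $\|\phi\|_S<\infty$, and let $(c_k)\in\ell^2(\Z)$ satisfy $c_j\leq2^{\delta_0|j-k|}c_k$ and $\|\nabla_{t,x}P_k\phi(0)\|_{L^2}\leq c_k$ for all $j,k\in\Z$. Then
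\begin{equation}\label{envelope}
\|\nabla_{t,x}P_k\phi\|_{L^\infty_tL^2_x}+2^{\frac k6}\|P_k\phi\|_{L^6_tL^\infty_x}\leq Cc_k,
\end{equation}
with $C$ independent of $k$.
\end{theorem}

The first assertion comes from \cite{ST2}. The second is the frequency envelope bound of \cite{ST1}, restricted to the energy component and one Strichartz component of the $S$ norm.

Localized data satisfy $\|\nabla_{t,x}P_k\phi(0)\|_{L^2}\leq C2^{-|k|}$, so we may take $c_k=C2^{-\delta|k|}$ with $\delta=\delta_0\wedge\frac18$. For the solutions in Theorem \ref{T:ST}, it follows that
\begin{equation}\label{A}
A:=\sup_{k\in\Z}\,2^{\delta|k|}\Big(\|\nabla_{t,x}P_k\phi\|_{L^\infty_tL^2_x}+2^{\frac k6}\|P_k\phi\|_{L^6_tL^\infty_x}\Big)<\infty.
\end{equation}
Thus a small amount of regularity persists on both sides of the scaling.

A free wave on $\R^{1+2}$ with smooth compactly supported data is bounded by
\begin{equation}\label{linear}
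C\langle t\rangle^{-\frac12}\big\langle|t|-|x|\big\rangle^{-\frac12}.
\end{equation}
A bound on the $S$ norm is invariant under time translation and so carries no rate of decay. One is led to ask whether large wave maps below the threshold nevertheless decay like free waves. Our main theorem says that they do.

\begin{theorem}\label{T:main}
Let $\phi$ be the solution of \eqref{WM} with localized data of energy less than $E(M)$. More generally, let $\phi$ be any global smooth solution with localized data which satisfies \eqref{A} for some $0<\delta\leq\frac18$. Then
\begin{equation}\label{decay}
\|\phi(t)-Q\|_{L^\infty_x}\leq C(M,Q,\delta,A)\,|t|^{-\frac12}
\end{equation}
for all $t\neq0$. If $\phi$ is not constant, then also
\begin{equation}\label{lower}
\liminf_{|t|\to\infty}\,|t|^{\frac12}\|\phi(t)-Q\|_{L^\infty_x}>0.
\end{equation}
\end{theorem}

The same argument locates the solution near the light cone, recovers the full profile \eqref{linear} up to a logarithm, and gives convergence to a free wave with no change of gauge. We state this for positive times.

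\begin{theorem}\label{T:cone}
Let $\phi$ be as in Theorem \ref{T:main}. There is $C=C(M,Q,\delta,A)$ such that, for $t\geq2$ and $2\leq U\leq t$,
\begin{align}
\int_{|x|\leq t-U}|\nabla_{t,x}\phi(t,x)|^2\,dx&\leq CU^{-2}\log U,\label{local energy}\\
|\phi(t,x)-Q|&\leq Ct^{-\frac12}\big\langle t-|x|\big\rangle^{-\frac12}\log t.\label{profile}
\end{align}
Moreover, there is a finite-energy solution of $\Box\psi_+=0$ with
\begin{equation}\label{scattering}
\big\|\nabla_{t,x}(\phi-\psi_+)(t)\big\|_{L^2_x}\leq Ct^{-\delta^2/10}\qquad\text{for $t\geq2$}.
\end{equation}
\end{theorem}

For the two model targets, the result reads as follows.

\begin{corollary}\label{C:model}
Let $\phi$ be a wave map with localized data, either into $\mathbb{S}^2$ with $E(\phi)<4\pi$, or into a hyperbolic space $\mathbb{H}^n$ with any energy. Then
\begin{equation*}
\sup_{x\in\R^2}\dist\big(\phi(t,x),Q\big)\leq C(\phi)\,|t|^{-\frac12}\qquad\text{for all $t\neq0$}.
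\end{equation*}
\end{corollary}

No derivative of order higher than $1+\delta$ enters the constants. On the other hand, we make no claim about the pointwise decay of $\nabla_{t,x}\phi$, and our constants are not linear in the data.

Pointwise decay for \eqref{WM} was previously known in two regimes. Christodoulou and Tahvildar-Zadeh \cite{CTZ93} obtained it in 1993 for large spherically symmetric maps, under geometric conditions on the target. Without symmetry, it follows from the vector field method when the data are small in a high-order norm; see Wong \cite{Wong17}. To our knowledge, the case of general large data has remained open. The hypothesis of small energy alone does not place the data in the second regime.

The question also belongs to a recent line of work which derives pointwise decay from scaling-critical spacetime bounds. Fan, Killip, Vi\c{s}an, and Zhao \cite{FKVZ24} did this for the mass-critical nonlinear Schr\"odinger equation, and suggested that the same should be possible for every nonlinear wave or Schr\"odinger equation with such bounds. See \cite{Kow24,QS26} for further semilinear results, and \cite{LSZ26} for optimal decay of small Schr\"odinger maps.

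We follow the scheme which Kowalski and Shan \cite{KS25} used for the generalized Korteweg--de Vries equation. One bootstraps a time-weighted $L^\infty$ norm, places the weight in a weak Lebesgue space, and controls what is left by Lorentz spacetime bounds that come from the persistence of regularity below the scaling.

The Duhamel formula, on which that argument rests, is replaced here by Morawetz's conformal identity \cite{Mor62}. This identity has an error term of no definite sign when the target is curved. The main new point is that the error is governed by the $L^4_tL^\infty_x$ norm of $\phi-Q$ (Proposition \ref{P:error}). Two facts make this possible: the curvature term annihilates the radial direction in $M$, and the conformal flux through outgoing cones is positive. Several ingredients are borrowed. Correcting a multiplier by a function of the distance in the target is a standard device \cite{CTZ93,SS98}, and averaging the flux over cones is a form of Alinhac's ghost weight \cite{Ali01}. Weighted fluxes have also been used for large semilinear waves in the plane by Wei and Yang \cite{WY20}.

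\subsection*{Notation}
We write $X\lesssim Y$ when $X\leq CY$, and $X\sim Y$ when also $Y\lesssim X$. Implicit constants may depend on $M$, $Q$, $\delta$, and $A$. They never depend on $t$, $T$, or the parameter $\Lambda$ introduced below. The symbols $\wedge$ and $\vee$ stand for minimum and maximum.

The Littlewood--Paley projections $P_k$, $k\in\Z$, act in $x$ and have smooth radial symbols supported where $|\xi|\sim2^k$. In polar coordinates $(r,\theta)$ we set
\begin{equation*}
u=t-r,\quad v=t+r,\quad L=\partial_t+\partial_r,\quad\Lb=\partial_t-\partial_r,\quad\Omega=\partial_\theta,\quad\nabla_\theta=r^{-1}\Omega.
\end{equation*}
For any symmetric bilinear form $B$, we then have
\begin{equation}\label{null}
B(\partial^\alpha\phi,\partial_\alpha\phi)=-B(L\phi,\Lb\phi)+B(\nabla_\theta\phi,\nabla_\theta\phi).
\end{equation}

From Section \ref{S:conformal} on, $\phi$ is a fixed solution as in Theorem \ref{T:main}, and
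\begin{equation*}
\psi=\phi-Q,\qquad m(t)=\|\psi(t)\|_{L^\infty_x}.
\end{equation*}
Compactness of $M$ gives $m\lesssim1$, and \eqref{A} gives $E(\phi)\lesssim1$. By time reversal it suffices to treat $t\geq0$. By finite speed of propagation, $\psi$ then vanishes where $u\leq-1$.

\section{Preliminaries}

This section collects three elementary inequalities and constructs the function on $M$ that corrects the conformal multiplier.

\subsection{Lorentz spaces}
We use only the weak spaces on an interval of time, with
\begin{equation*}
\|f\|_{L^{q,\infty}}=\sup_{s>0}\,s\,\big|\{t:|f(t)|>s\}\big|^{\frac1q}.
\end{equation*}
In particular, $t^{-\frac12}$ has norm one in $L^{2,\infty}(0,\infty)$.

\begin{lemma}[Interpolation]\label{L:interp}
Let $4<q<\infty$ and $\sigma=\frac{q-4}{2q-4}$, so that $\sigma<\frac12$. Then
\begin{equation*}
\|f\|_{L^4}\lesssim_q\|f\|_{L^{2,\infty}}^\sigma\|f\|_{L^{q,\infty}}^{1-\sigma}.
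\end{equation*}
\end{lemma}

\begin{proof}
We have
\begin{equation*}
\|f\|_{L^4}^4\leq4\int_0^\infty s^3\Big(s^{-2}\|f\|_{L^{2,\infty}}^2\wedge s^{-q}\|f\|_{L^{q,\infty}}^q\Big)\,ds.
\end{equation*}
Split the integral at the point where the two bounds agree.
\end{proof}

\subsection{Sobolev inequalities}
The first inequality is of Klainerman--Sobolev type \cite{Kla85}, but uses only one rotation. We write $\bar f(r)$ for the mean of $f$ over the circle of radius $r$.

\begin{lemma}\label{L:rotation}
Suppose that $f\in C_c^\infty(\R^2)$ satisfies $\|\nabla P_kf\|_{L^2}\lesssim2^{-\delta|k|}$ for all $k\in\Z$. Then
\begin{equation*}
r\,|f(r,\theta)-\bar f(r)|^2\lesssim\|\Omega f\|_{L^2}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $f$ is real-valued. Let $f_k=P_k(f-\bar f)$. Since $P_k$ commutes with rotations, $f_k$ has mean zero on every circle centered at the origin, and $\Omega f_k=P_k\Omega f$. Hence
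\begin{equation*}
|f_k(r,\theta)|^2\leq2\|f_k(r,\cdot)\|_{L^2_\theta}\|\Omega f_k(r,\cdot)\|_{L^2_\theta}.
\end{equation*}
If $F$ is $f_k$ or $\Omega f_k$, then integration from $r$ to infinity gives
\begin{equation*}
r\|F(r,\cdot)\|_{L^2_\theta}^2\leq2\|F\|_{L^2}\|\nabla F\|_{L^2}\lesssim2^k\|F\|_{L^2}^2.
\end{equation*}
Therefore $r|f_k|^2\lesssim2^k\|P_kf\|_{L^2}\|\Omega f\|_{L^2}\lesssim2^{-\delta|k|}\|\Omega f\|_{L^2}$. Take square roots and sum in $k$.
\end{proof}

The second is a local form of the Brezis--Wainger inequality \cite{BW80}.

\begin{lemma}\label{L:log}
Let $D\subset\R^2$ be the closed unit disc, $2<p<\infty$, and $N\geq2$. If $F\in C^1(D)$ and $\|\nabla F\|_{L^p(D)}\leq N$, then
\begin{equation*}
|F(0)|\lesssim_p\|F\|_{H^1(D)}\sqrt{\log N}+N^{-1}.
\end{equation*}
\end{lemma}

\begin{proof}
Take a smooth cutoff $\zeta$, supported in the interior of $D$ and equal to $1$ for $|y|\leq\frac12$. Then $|F(0)|\lesssim\int|y|^{-1}|\nabla(\zeta F)|\,dy$. Define $\varrho\leq\frac14$ by $\varrho^{1-2/p}=N^{-2}$. By H\"older's inequality, the region $|y|\leq\varrho$ contributes $O(\varrho^{1-2/p}N)$, and the region $|y|>\varrho$ contributes $O\big(\|F\|_{H^1(D)}\sqrt{\log(1/\varrho)}\big)$.
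\end{proof}

\subsection{A regularized distance}
Choose $\rho>0$ so that $3\rho$ is less than the injectivity radius at $Q$. Let $\chi$ be a smooth function on $[0,\infty)$ with $0\leq\chi'\leq1$, such that $\chi(s)=s$ on $[0,\rho]$ and $\chi$ is constant on $[2\rho,\infty)$. On $M$ we define
\begin{equation*}
h=\tfrac12\chi\big(\dist(\cdot,Q)\big)^2,\qquad w=h-\tfrac12|\nabla h|^2,\qquad B=\nabla^2h-g,
\end{equation*}
where the gradient and the Hessian are those of $M$.

\begin{lemma}\label{L:h}
The function $h$ is smooth, and for all $y\in M$,
\begin{equation}\label{h bounds}
h(y)\sim|y-Q|^2,\qquad w(y)\geq0,\qquad|B_y|\lesssim|y-Q|^2.
\end{equation}
If $\dist(y,Q)<\rho$, then
\begin{equation}\label{radial}
B_y(\nabla h,\cdot\,)=0.
\end{equation}
\end{lemma}

\begin{proof}
The intrinsic and extrinsic distances on $M$ are comparable, which gives the first claim. The second follows from $w=\frac12\chi^2\big(1-(\chi')^2\big)$.

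In normal coordinates $z$ near $Q$, we have $h=\frac12|z|^2$ and $g_{ij}=\delta_{ij}+O(|z|^2)$, while the Christoffel symbols are $O(|z|)$. Hence $B_{ij}=\delta_{ij}-\Gamma^l_{ij}z_l-g_{ij}=O(|z|^2)$. Away from $Q$, it is enough that $B$ is bounded.

Finally, $B(\nabla h,\cdot\,)=d\big(\frac12|\nabla h|^2-h\big)=-dw$, and $w=0$ where $\dist(\cdot,Q)<\rho$.
\end{proof}

\section{Conformal estimates}\label{S:conformal}

In this section, we derive the conformal identity and estimate its error term. Let
\begin{equation*}
H=h(\phi),\qquad V=(\nabla h)(\phi),\qquad W=w(\phi),
\end{equation*}
and note that $|V|^2\leq2H\sim|\psi|^2$. The weighted null derivatives
\begin{equation}\label{ab}
a=vL\phi+V,\qquad b=u\Lb\phi+V
\end{equation}
are tangent to $M$ along $\phi$. We define the conformal energy and its density by
\begin{equation}\label{density}
\cK(t)=\int_{\R^2}\mathsf e(t,x)\,dx,\qquad\mathsf e=\tfrac14|a|^2+\tfrac14|b|^2+\tfrac14(u^2+v^2)|\nabla_\theta\phi|^2+W.
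\end{equation}
All four terms are nonnegative. Since the data are localized, $\cK(0)\lesssim1$.

\begin{lemma}[Conformal identity]\label{L:identity}
The density $\mathsf e$ is smooth. There is a smooth vector field $\mathsf j$, vanishing where $u\leq-1$, such that
\begin{align}
\partial_t\mathsf e-\dive\mathsf j&=\mathsf n:=tB(L\phi,\Lb\phi)-tB(\nabla_\theta\phi,\nabla_\theta\phi),\label{divergence}\\
\mathsf e+\tfrac xr\cdot\mathsf j&=\tfrac12|a|^2+\tfrac12u^2|\nabla_\theta\phi|^2+W.\label{flux density}
\end{align}
\end{lemma}

\begin{proof}
Let $\eta=\operatorname{diag}(-1,1,1)$ and $\mathcal L=g(\partial^\alpha\phi,\partial_\alpha\phi)$. The stress-energy tensor
\begin{equation*}
\Theta_{\alpha\beta}=g(\partial_\alpha\phi,\partial_\beta\phi)-\tfrac12\eta_{\alpha\beta}\mathcal L
\end{equation*}
is divergence free and has trace $-\frac12\mathcal L$. The vector field
\begin{equation*}
K=(t^2+r^2)\partial_t+2tr\partial_r=\tfrac12(v^2L+u^2\Lb)
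\end{equation*}
satisfies $\partial_\alpha K_\beta+\partial_\beta K_\alpha=4t\eta_{\alpha\beta}$, so $\partial^\alpha(\Theta_{\alpha\beta}K^\beta)=-t\mathcal L$. Because $\phi$ is a wave map, we also have $\Box H=\nabla^2h(\partial^\alpha\phi,\partial_\alpha\phi)$. Consequently,
\begin{equation*}
\partial^\alpha\big(\Theta_{\alpha\beta}K^\beta+t\partial_\alpha H-H\partial_\alpha t\big)=tB(\partial^\alpha\phi,\partial_\alpha\phi)=-\mathsf n,
\end{equation*}
where the last step uses \eqref{null}. Adding $\dive(xH)$ to the time component of this current and $x\,\partial_tH$ to its spatial part does not change the divergence. Thus $\partial_t\tilde{\mathsf e}-\dive\mathsf j=\mathsf n$, where
\begin{equation*}
\tilde{\mathsf e}=\Theta(\partial_t,K)+(t\partial_t+r\partial_r+1)H,\qquad\mathsf j_i=\Theta(\partial_i,K)+t\partial_iH+x_i\partial_tH.
\end{equation*}

It remains to complete squares. We have
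\begin{equation*}
\Theta(L,L)=|L\phi|^2,\qquad\Theta(\Lb,\Lb)=|\Lb\phi|^2,\qquad\Theta(L,\Lb)=|\nabla_\theta\phi|^2,
\end{equation*}
and $t\partial_t+r\partial_r=\frac12(vL+u\Lb)$. Hence
\begin{align*}
\tilde{\mathsf e}&=\tfrac14\big(v^2|L\phi|^2+u^2|\Lb\phi|^2+(u^2+v^2)|\nabla_\theta\phi|^2\big)+\tfrac12(vLH+u\Lb H)+H,\\
\tilde{\mathsf e}+\tfrac xr\cdot\mathsf j&=\tfrac12\big(v^2|L\phi|^2+u^2|\nabla_\theta\phi|^2\big)+vLH+H.
\end{align*}
Since $LH=g(V,L\phi)$, $\Lb H=g(V,\Lb\phi)$, and $H=\frac12|V|^2+W$, the first line equals $\mathsf e$ and the second is \eqref{flux density}.
\end{proof}

For $0<T<\infty$, define
\begin{equation}\label{Lambda}
\cN(T)=\int_0^T\!\!\int_{\R^2}|\mathsf n|\,dx\,dt,\qquad\Lambda(T)=\big(1+\cK(0)+\cN(T)\big)^{\frac12}.
\end{equation}
Both are finite, because $\phi$ is smooth and $\psi(t)$ has compact support. The single quantity $\Lambda(T)$ controls the conformal energy and its flux.

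\begin{corollary}\label{C:flux}
Let $\Lambda=\Lambda(T)$. Then $\cK(t)\leq\Lambda^2$ for $0\leq t\leq T$. Moreover, for every measurable $\omega:[-1,\infty)\to[0,\infty)$,
\begin{equation}\label{ghost}
\int_0^T\!\!\int_{|x|\leq t+1}\omega(t-|x|)\,|a|^2\,dx\,dt\leq4\Lambda^2\int_{-1}^\infty\omega(s)\,ds.
\end{equation}
\end{corollary}

\begin{proof}
For the first claim, integrate \eqref{divergence} over $[0,t]\times\R^2$. For the second, fix $s\in[-1,T]$ and integrate \eqref{divergence} over $\{0\leq t\leq T,\ |x|\leq t-s\}$. As $\mathsf e\geq0$, \eqref{flux density} gives
\begin{equation*}
\tfrac12\int_{s\vee0}^T\int_{|x|=t-s}|a|^2\,d\mathcal H^1\,dt\leq\cK(T)+\cN(T)\leq2\Lambda^2.
\end{equation*}
Now multiply by $\omega(s)$ and integrate in $s$.
\end{proof}

Fix $c_0>0$ so that $|y-Q|\leq c_0$ implies $\dist(y,Q)<\rho$ for $y\in M$. The following is our substitute for an estimate of the Duhamel term.

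\begin{proposition}[Nonlinear estimate]\label{P:error}
Let $\Lambda=\Lambda(T)$ and $J=\{t\in[0,T]:m(t)>c_0\}$. Then
\begin{equation}\label{error}
\cN(T)\lesssim\Lambda^{\frac32}\|m\|_{L^4(0,T)}^2+\int_Jt\,dt.
\end{equation}
\end{proposition}

\begin{proof}
At every time, $\int|\mathsf n|\,dx\lesssim tE(\phi)\lesssim t$. This accounts for $t\in J$.

Suppose now that $t\in[0,T]\setminus J$. By \eqref{radial}, we have $B(V,\cdot\,)=0$, so \eqref{ab} yields
\begin{equation*}
tB(L\phi,\Lb\phi)=\tfrac tvB(a,\Lb\phi)=\tfrac t{uv}B(a,b).
\end{equation*}
We use the first expression for $u\leq\Lambda$ and the second for $u>\Lambda$. As $t\leq v$ and $|B|\lesssim m^2$, this gives
\begin{equation}\label{three terms}
|\mathsf n|\lesssim m^2\Big(\mathbf 1_{-1\leq u\leq\Lambda}\,|a||\Lb\phi|+\mathbf 1_{u>\Lambda}\,u^{-1}|a||b|+t|\nabla_\theta\phi|^2\Big).
\end{equation}

With all norms taken over $0\leq t\leq T$, Corollary \ref{C:flux} and conservation of energy give
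\begin{align*}
\|\mathbf 1_{-1\leq u\leq\Lambda}\,a\|_{L^2_{t,x}}&\lesssim\Lambda^{\frac32},&\|\Lb\phi\|_{L^\infty_tL^2_x}&\lesssim1,\\
\|\mathbf 1_{u>\Lambda}\,u^{-1}a\|_{L^2_{t,x}}&\lesssim\Lambda^{\frac12},&\|b\|_{L^\infty_tL^2_x}&\lesssim\Lambda.
\end{align*}
So the first two terms inside the parentheses in \eqref{three terms} have $L^2_tL^1_x$ norm $O(\Lambda^{\frac32})$. The same holds for the third, since
\begin{equation*}
t\|\nabla_\theta\phi(t)\|_{L^2_x}^2\lesssim t\wedge\Lambda^2t^{-1}\qquad\text{and}\qquad\big\|t\wedge\Lambda^2t^{-1}\big\|_{L^2(0,\infty)}\sim\Lambda^{\frac32}.
\end{equation*}
The Cauchy--Schwarz inequality in $t$ now proves \eqref{error}.
\end{proof}

\section{Spacetime bounds}

Two bounds on $m$ will be combined in \eqref{error}. The first comes from \eqref{A} and does not involve the conformal energy. Its exponent $\frac1\delta$ is finite only because \eqref{A} gains a power at low frequencies. From now on, let $p>2$ be defined by $1-\frac2p=\frac\delta2$.

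\begin{proposition}[Lorentz spacetime bound]\label{P:lorentz}
We have
\begin{equation}\label{lorentz}
\|m\|_{L^{1/\delta,\infty}(\R)}\lesssim1.
\end{equation}
In addition, at every time,
\begin{equation}\label{gradient}
\|\nabla\psi(t)\|_{L^p_x}\lesssim m(t)^{\frac\delta2}\lesssim1.
\end{equation}
\end{proposition}

\begin{proof}
Let $k\leq0$. By \eqref{A}, Bernstein's inequality, and $\delta<\frac16$,
\begin{equation*}
\|P_{\leq k}\psi\|_{L^\infty_{t,x}}\leq C_12^{\delta k},\qquad\|P_{>k}\psi\|_{L^6_tL^\infty_x}\lesssim\sum_{j>k}2^{-\frac j6-\delta|j|}\lesssim2^{(\delta-\frac16)k}.
\end{equation*}
Enlarging $C_1$, we may assume that $m\leq C_1$. Chebyshev's inequality gives
\begin{equation*}
\big|\{t:m(t)>2C_12^{\delta k}\}\big|\lesssim2^{-6\delta k}\,2^{(6\delta-1)k}=2^{-k},
\end{equation*}
and \eqref{lorentz} follows.

For \eqref{gradient}, interpolate between $L^2$ and $L^\infty$ to obtain
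\begin{equation*}
\|\nabla P_k\psi\|_{L^p}\lesssim\big(2^{-\delta|k|}\big)^{1-\frac\delta2}\big(2^km\big)^{\frac\delta2}.
\end{equation*}
This is summable over $k\in\Z$, since $1-\frac\delta2>\frac12$.
\end{proof}

The second bound converts conformal energy into decay at a fixed time. In two dimensions, $\cK$ does not control $\|\psi\|_{L^2}$, so we begin by estimating $\psi$ on circles.

\begin{lemma}\label{L:circles}
Suppose that $\Lambda\geq1$, $t\geq8\Lambda$, and $\cK(t)\leq\Lambda^2$. Let $G(r)=\int_0^{2\pi}H(t,r,\theta)\,d\theta$. Then
\begin{equation}\label{G}
G(r)\lesssim
\begin{cases}
\dfrac\Lambda t&\text{if $r\geq t-\Lambda$},\\[3mm]
\dfrac{\Lambda^2}{ut}\Big(\log\dfrac{eu}\Lambda+\log\dfrac tr\Big)&\text{if $0<r\leq t-\Lambda$}.
\end{cases}
\end{equation}
Moreover, for $\Lambda\leq U\leq t$,
\begin{equation}\label{interior energy}
\int_{|x|\leq t-U}\Big(|\nabla_{t,x}\phi|^2+\frac{|\psi|^2}{u^2}\Big)\,dx\lesssim\frac{\Lambda^2}{U^2}\log\frac{eU}\Lambda.
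\end{equation}
\end{lemma}

\begin{proof}
If $t-\Lambda\leq r\leq t+1$, then $|\psi(r,\theta)|^2\leq2\Lambda\int_r^{t+1}|\partial_r\phi(s,\theta)|^2\,ds$, and $s\sim t$ in this integral. Integration in $\theta$ gives the first case of \eqref{G}.

Now let $0<r\leq t-\Lambda$. From $2\partial_r=L-\Lb$ and \eqref{ab},
\begin{equation*}
2uv\,\partial_r\phi=ua-vb+2rV.
\end{equation*}
Pair this with $V$, and use $\partial_r(uv)=-2r$ and $|V|^2=2H-2W$. The result is
\begin{equation}\label{ODE}
\partial_r(uvH)=\tfrac12g(V,ua-vb)-2rW.
\end{equation}
Put $Y=uvG$ and $n(r)^2=\int_0^{2\pi}(|a|^2+|b|^2)\,d\theta$. Since $0<u\leq v$ and $|V|^2\leq2H$, \eqref{ODE} implies
\begin{equation*}
-Y'(r)\lesssim Y(r)^{\frac12}\Big(\frac vu\Big)^{\frac12}n(r)+r\int_0^{2\pi}W\,d\theta.
\end{equation*}
The first case of \eqref{G} gives $Y(t-\Lambda)\lesssim\Lambda^2$. The bound on $\cK(t)$ gives $\int n(s)^2s\,ds\lesssim\Lambda^2$ and $\int W\,dx\leq\Lambda^2$. Let $Y^*$ be the maximum of $Y$ on $[r,t-\Lambda]$. Integrating inward from $t-\Lambda$ and applying Cauchy--Schwarz, we obtain
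\begin{equation*}
Y^*\lesssim\Lambda^2+\Lambda\,(Y^*I)^{\frac12},\qquad\text{where}\quad I=\int_r^{t-\Lambda}\frac{t+s}{(t-s)s}\,ds\leq2\log\frac u\Lambda+\log\frac tr.
\end{equation*}
Thus $Y^*\lesssim\Lambda^2(1+I)$. As $v\geq t$, this is the second case of \eqref{G}.

Using \eqref{G} and $\frac rt\log\frac tr\leq1$, we find
\begin{equation*}
\int_{|x|\leq t-U}\frac{|\psi|^2}{u^2}\,dx\lesssim\Lambda^2\int_U^\infty\log\frac{eu}\Lambda\,\frac{du}{u^3}\lesssim\frac{\Lambda^2}{U^2}\log\frac{eU}\Lambda.
\end{equation*}
Where $u>0$, \eqref{ab} and \eqref{density} show that $|\nabla_{t,x}\phi|^2\lesssim u^{-2}(\mathsf e+|\psi|^2)$. This completes the proof of \eqref{interior energy}.
\end{proof}

\begin{proposition}[Decay from conformal energy]\label{P:decay}
Suppose that $\Lambda\geq1$, $t\geq0$, and $\cK(t)\leq\Lambda^2$. Then
\begin{equation}\label{fixed time}
t\,m(t)^2\lesssim\Lambda\log(e\Lambda).
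\end{equation}
If in addition $t\geq8\Lambda$ and $|x|\leq\frac t8$, then
\begin{equation}\label{center}
|\psi(t,x)|^2\lesssim\frac{\Lambda^2}{t^2}\,\log\frac{et}\Lambda\,\log t.
\end{equation}
\end{proposition}

\begin{proof}
Since $m\lesssim1$, we may assume $t\geq8\Lambda$.

Consider first $r\geq\frac t8$. By \eqref{G}, $|\bar\psi(r)|^2\lesssim G(r)\lesssim\Lambda/t$. By \eqref{density}, $\|\Omega\psi\|_{L^2}\leq\|v\nabla_\theta\phi\|_{L^2}\lesssim\Lambda$. Lemma \ref{L:rotation} applies thanks to \eqref{A}, and gives $|\psi-\bar\psi|^2\lesssim\Lambda/t$. So $|\psi|^2\lesssim\Lambda/t$ in this region.

For $|x|\leq\frac t8$, let $F(y)=\psi(t,x+\frac t8y)$ on the unit disc $D$. Using \eqref{interior energy} with $U=\frac t2$, and then \eqref{gradient},
\begin{equation*}
\|F\|_{H^1(D)}^2\lesssim\frac{\Lambda^2}{t^2}\log\frac{et}\Lambda,\qquad\|\nabla F\|_{L^p(D)}\lesssim t.
\end{equation*}
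Lemma \ref{L:log} with $N\sim t$ yields \eqref{center}. Finally, $\log t\leq\log\frac{et}\Lambda\cdot\log(e\Lambda)$ and $\frac\Lambda t\log^2\frac{et}\Lambda\lesssim1$. So \eqref{center} implies \eqref{fixed time} in this region as well.
\end{proof}

\section{Proof of dispersive decay}

We now close the bootstrap and then deduce the remaining statements of the introduction.

\begin{proof}[Proof of \eqref{decay}]
For $0<T<\infty$, let
\begin{equation*}
\|\phi\|_{X(T)}=\sup_{0\leq t\leq T}t^{\frac12}m(t),
\end{equation*}
and let $\Lambda=\Lambda(T)$ be as in \eqref{Lambda}. Corollary \ref{C:flux} and Proposition \ref{P:decay} give
\begin{equation}\label{X from Lambda}
\|\phi\|_{X(T)}^2\lesssim\Lambda\log(e\Lambda).
\end{equation}

We next bound $\Lambda$ in terms of $\|\phi\|_{X(T)}$. Placing the weight $t^{-\frac12}$ in $L^{2,\infty}$, we have $\|m\|_{L^{2,\infty}(0,T)}\leq\|\phi\|_{X(T)}$. Lemma \ref{L:interp} with $q=\frac1\delta$ and \eqref{lorentz} then give
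\begin{equation*}
\|m\|_{L^4(0,T)}\lesssim\|\phi\|_{X(T)}^\sigma,\qquad\sigma=\frac{1-4\delta}{2-4\delta}<\frac12.
\end{equation*}
The set $J$ in Proposition \ref{P:error} has measure $O(1)$ by \eqref{lorentz}, and every $t\in J$ satisfies $t\leq c_0^{-2}\|\phi\|_{X(T)}^2$. Hence \eqref{Lambda} and \eqref{error} imply
\begin{equation}\label{Lambda from X}
\Lambda^2\lesssim1+\Lambda^{\frac32}\|\phi\|_{X(T)}^{2\sigma}+\|\phi\|_{X(T)}^2.
\end{equation}

Inserting \eqref{X from Lambda} into \eqref{Lambda from X}, we arrive at
\begin{equation*}
\Lambda^2\lesssim\Lambda^{\frac32+\sigma}\log(e\Lambda).
\end{equation*}
Since $\Lambda$ is finite and $\frac32+\sigma<2$, this forces $\Lambda\leq\Lambda_*$ for some $\Lambda_*=\Lambda_*(M,Q,\delta,A)$ that is independent of $T$. Letting $T\to\infty$, we conclude that
\begin{equation}\label{bounded}
\sup_{t\geq0}\cK(t)\leq\Lambda_*^2,
\end{equation}
and \eqref{decay} follows from \eqref{X from Lambda}.
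\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cone}]
By \eqref{bounded}, Lemma \ref{L:circles} and Proposition \ref{P:decay} hold with $\Lambda=\Lambda_*$. Estimate \eqref{local energy} follows from conservation of energy when $U\leq8\Lambda_*$, and from \eqref{interior energy} otherwise.

We turn to \eqref{profile} at a point $(t,r,\theta)$. If $u\leq16\Lambda_*$, it follows from \eqref{decay} and the support of $\psi$. If $u>16\Lambda_*$ and $r\leq\frac t8$, it follows from \eqref{center}. In the remaining case, define on the unit disc
\begin{equation*}
F(y)=\psi\big(t,r+\tfrac u{16}y_1,\theta+y_2\big).
\end{equation*}
At the points $x'$ which occur here, $|x'|\sim t$ and $\frac u2\leq t-|x'|\leq2u$. Also $dy\sim(ut)^{-1}dx'$ and $|\nabla F|\lesssim u|\partial_r\phi|+|\Omega\phi|$. From \eqref{interior energy} with $U=\frac u2$, the bound $\|\Omega\phi\|_{L^2}\lesssim1$, and \eqref{gradient}, we get
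\begin{equation*}
\|F\|_{H^1(D)}^2\lesssim\frac{\log u}{ut},\qquad\|\nabla F\|_{L^p(D)}\lesssim t.
\end{equation*}
Lemma \ref{L:log} now gives \eqref{profile}.

It remains to prove \eqref{scattering}. By \eqref{profile}, $\|\psi(t)\|_{L^2}\lesssim\log^2t$ for $t\geq2$. Since $vL\phi=a-V$, \eqref{bounded} then yields
\begin{equation}\label{good}
\|L\phi(t)\|_{L^2}+\|\nabla_\theta\phi(t)\|_{L^2}\lesssim t^{-1}\log^2t.
\end{equation}
By \eqref{WM}, \eqref{null}, and $\Lb=L-2\partial_r$,
\begin{equation*}
|\Box\psi|\lesssim|L\phi|^2+|\nabla_\theta\phi|^2+|L\phi||\nabla\psi|.
\end{equation*}
From \eqref{gradient} and \eqref{decay}, we have $\|\nabla\psi(t)\|_{L^p}\lesssim t^{-\delta/4}$. Bernstein's inequality therefore gives
\begin{equation*}
\|P_k\Box\psi(t)\|_{L^2}\lesssim2^kt^{-2}\log^4t+2^{\frac{2k}p}t^{-1-\frac\delta4}\log^2t\lesssim(1+2^k)\,t^{-1-\frac\delta5}.
\end{equation*}
Let $\mathcal U(t)$ be the free wave group, which is unitary on $\dot H^1\times L^2$, and set $z(t)=\mathcal U(-t)(\psi,\partial_t\psi)(t)$. For $t'\geq t\geq2$, the Duhamel formula and \eqref{A} show that
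\begin{equation*}
\|z(t')-z(t)\|_{\dot H^1\times L^2}\lesssim\sum_{k\in\Z}\Big((1+2^k)t^{-\frac\delta5}\wedge2^{-\delta|k|}\Big)\lesssim t^{-\delta^2/10}.
\end{equation*}
In the last step we used the first bound for $|k|\leq\frac\delta{10}\log_2t$ and the second for all other $k$. Thus $z(t)$ converges as $t\to\infty$, and the free wave $\psi_+$ with the limit as its data satisfies \eqref{scattering}.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
As $\phi$ is not constant, $E=E(\phi)>0$. By \eqref{local energy}, there is a fixed $U\geq2$ such that, for all $t\geq U$,
\begin{equation*}
\int_{R_t}|\nabla_{t,x}\phi|^2\,dx\geq E,\qquad\text{where}\quad R_t=\{t-U\leq|x|\leq t+1\}.
\end{equation*}
Since $\partial_t\phi=L\phi-\partial_r\phi$, \eqref{good} implies that $\|\nabla\psi(t)\|_{L^2(R_t)}\geq\frac12\sqrt E$ for large $t$. On the other hand, $|R_t|\lesssim Ut$. Hence for every $k\geq0$,
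\begin{align*}
\|\nabla\psi(t)\|_{L^2(R_t)}&\leq|R_t|^{\frac12}\|\nabla P_{\leq k}\psi(t)\|_{L^\infty}+\|\nabla P_{>k}\psi(t)\|_{L^2}\\
&\leq C(Ut)^{\frac12}2^km(t)+C2^{-\delta k}.
\end{align*}
Fixing $k$ with $C2^{-\delta k}\leq\frac14\sqrt E$ proves \eqref{lower}. This completes the proof of Theorem \ref{T:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:model}]
The first case is Theorem \ref{T:main}, because $E(\mathbb S^2)=4\pi$.

For the second, let $\pi:\mathbb H^n\to M$ be a Riemannian covering of a closed hyperbolic manifold. Negative curvature rules out nonconstant finite-energy harmonic maps $\R^2\to M$, so $E(M)=\infty$. Theorem \ref{T:main} thus applies to $\pi\circ\phi$.

For large $|t|$, the image of $\pi\circ\phi(t)$ lies in a small evenly covered ball about $\pi(Q)$. As $\R^2$ is connected and $\phi(t)=Q$ near spatial infinity, the image of $\phi(t)$ lies in the sheet containing $Q$. On this sheet, $\pi$ preserves the distance to $Q$, and the estimate follows. For bounded $|t|$, the map $\phi$ is continuous and equals $Q$ outside a compact set, so the estimate holds after enlarging $C(\phi)$.
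\end{proof}

\begin{thebibliography}{99}

\bibitem{Ali01}
S.~Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. \textbf{145} (2001), 597--618.

\bibitem{BW80}
H.~Brezis and S.~Wainger, \emph{A note on limiting cases of Sobolev embeddings and convolution inequalities}, Comm. Partial Differential Equations \textbf{5} (1980), 773--789.

\bibitem{CTZ93}
D.~Christodoulou and A.~S. Tahvildar-Zadeh, \emph{On the asymptotic behavior of spherically symmetric wave maps}, Duke Math. J. \textbf{71} (1993), 31--69.

\bibitem{FKVZ24}
C.~Fan, R.~Killip, M.~Vi\c{s}an, and Z.~Zhao, \emph{Dispersive decay for the mass-critical nonlinear Schr\"odinger equation}, arXiv:2403.09989.

\bibitem{Kla85}
S.~Klainerman, \emph{Uniform decay estimates and the Lorentz invariance of the classical wave equation}, Comm. Pure Appl. Math. \textbf{38} (1985), 321--332.

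\bibitem{Kow24}
M.~Kowalski, \emph{Dispersive decay for the energy-critical nonlinear Schr\"odinger equation}, arXiv:2411.01466.

\bibitem{KS25}
M.~Kowalski and M.~Shan, \emph{On dispersive decay for the generalized Korteweg--de Vries equation}, arXiv preprint, October 2025.

\bibitem{KS12}
J.~Krieger and W.~Schlag, \emph{Concentration compactness for critical wave maps}, EMS Monographs in Mathematics, European Mathematical Society, 2012.

\bibitem{LSZ26}
Z.~Li, X.~Sun, and L.~Zhao, \emph{Optimal decay and pointwise asymptotics for two dimensional Schr\"odinger maps}, arXiv:2611.37064.

\bibitem{Mor62}
C.~S. Morawetz, \emph{The limiting amplitude principle}, Comm. Pure Appl. Math. \textbf{15} (1962), 349--361.

\bibitem{QS26}
J.~Qian and M.~Song, \emph{Dispersive decay for the mass-critical Schr\"odinger equation when $d\geq3$}, arXiv:2607.22054.

\bibitem{SS98}
J.~Shatah and M.~Struwe, \emph{Geometric wave equations}, Courant Lecture Notes in Mathematics, vol.~2, 1998.

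\bibitem{ST1}
J.~Sterbenz and D.~Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. \textbf{298} (2010), 139--230.

\bibitem{ST2}
J.~Sterbenz and D.~Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. \textbf{298} (2010), 231--264.

\bibitem{Tao01}
T.~Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. \textbf{224} (2001), 443--544.

\bibitem{Tao09}
T.~Tao, \emph{Global regularity of wave maps III--VII}, arXiv preprints, 2008--2009.

\bibitem{Tat01}
D.~Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. \textbf{123} (2001), 37--77.

\bibitem{Tat05}
D.~Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. \textbf{127} (2005), 293--377.

\bibitem{WY20}
D.~Wei and S.~Yang, \emph{On the global behaviors for defocusing semilinear wave equations in $\R^{1+2}$}, arXiv preprint, 2020.

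\bibitem{Wong17}
W.~W.~Y. Wong, \emph{Small data global existence and decay for two dimensional wave maps}, arXiv preprint, 2017.

\end{thebibliography}

\end{document}
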